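\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\QQ}{\mathfrak{Q}}
\newcommand{\oa}{\mathsf{a}}
\newcommand{\od}{\mathsf{d}}
\newcommand{\ee}{\mathsf{e}}

\begin{document}
\title{Colored ASEP with Open Boundaries:\\
Stationary Measures from Yang--Baxter and Reflection Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the stationary measure of the multi-species Asymmetric Simple Exclusion
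Process on a finite interval with two open boundaries, for any number of species and
general rates $q,\alpha,\beta,\gamma,\delta$. Constructions by tableaux or queues were
previously known in rank one and, in higher rank, at the single point
$q=\gamma=\delta=0$, $\alpha=\beta=1$.

The measure is a product of transfer matrices, one for each pair of opposite colors.
Each of them combines a two-layer weight for the rank-one process with a stochastic
vertex model drawn by billiard trajectories. In an explicit range of rates, which meets
all three phases of the open ASEP, the formula is an exact sampling algorithm.

With spectral parameters, our partition functions solve the boundary quantum
Knizhnik--Zamolodchikov equations in every sector. They give stationary measures for
colored six-vertex models on a strip, and a formula for all Koornwinder polynomials.
Their top-degree part gives the stationary vector of the twisted cylinder operator of
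Aggarwal--Nicoletti--Petrov, so the mASEP on the ring is a degeneration of our result.
\end{abstract}

\section{Introduction}

\subsection{Background}

Fix $N\ge1$ and a partition $\lambda=(\lambda_1\ge\dots\ge\lambda_N\ge0)$ with
$n=\lambda_1\ge1$. Let $\Omega_\lambda\subset\{-n,\dots,n\}^N$ be the set of signed
permutations of $\lambda$. The \emph{multi-species open ASEP} (open mASEP) of rank $n$
is the continuous-time Markov chain on $\Omega_\lambda$ with the following moves.
\begin{enumerate}[$\bullet$]
\item Neighboring colors $\eta_i,\eta_{i+1}$ trade places at rate $1$ if
$\eta_i>\eta_{i+1}$, and at rate $q$ if $\eta_i<\eta_{i+1}$.
\item The color $\eta_1$ changes sign at rate $\alpha$ if it is negative, and at rate
$\gamma$ if it is positive.
\item The color $\eta_N$ changes sign at rate $\beta$ if it is positive, and at rate
$\delta$ if it is negative.
\end{enumerate}
We assume $q\in[0,1)$, $\alpha,\beta>0$, and $\gamma,\delta\ge0$. The chain is then
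irreducible, and we write $\pi_\lambda$ for its stationary distribution. The case
$\lambda=(1^N)$ is the usual open ASEP, and $\lambda=(1^k,0^{N-k})$ is the open ASEP
with $N-k$ second class particles.

\medskip
On the ring, the stationary measure is well understood. Ferrari--Martin \cite{FM07} and
Martin \cite{Mar20} sample it by multiline queues, and Prolhac--Evans--Mallick
\cite{PEM09} write it as a matrix product. Corteel--Mandelshtam--Williams \cite{CMW22}
refine the queues to a formula for Macdonald polynomials. Aggarwal--Nicoletti--Petrov
\cite{ANP25} express the measure through a queue vertex model on the cylinder, and prove
by the Yang--Baxter equation that this model is stationary under products of
$R$-matrices taken around the ring.

\medskip
Much less is known on the interval. Rank one is solved by the matrix ansatz of
Derrida--Evans--Hakim--Pasquier \cite{DEHP93} and Uchiyama \cite{Uch08}, and by rhombic
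staircase tableaux \cite{CMW17}, \cite{CMW24}. In general rank,
Cantini--Garbali--de Gier--Wheeler \cite{CGGW16}, extending Cantini \cite{Can17}, related
$\pi_\lambda$ to Koornwinder polynomials. They showed that the partition function is a
product of $n$ rank-one partition functions. This suggests that $\pi_\lambda$ can be
assembled from $n$ independent rank-one objects. Mandelshtam--Valencia-Porras \cite{MV26}
recently achieved this for $q=\gamma=\delta=0$ and $\alpha=\beta=1$, using crystals of
type $C$. For other rates the problem has remained open; see the introductions of
\cite{MV26} and \cite{CKK26}.

\subsection{Main results and methods}\label{sub:results}

We assemble $\pi_\lambda$ from rank-one objects for general rates. Put
\[
k_r=\#\{i:\lambda_i>r\},\qquad r=0,\dots,n-1.
\]
Our rank-one objects are pairs $(\sigma,\tau)$ of vectors in $\{-1,0,1\}^N$ with the same
support. Such a pair has an explicit weight $\varphi(\sigma,\tau)$, given by
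\eqref{eq:phi} with $p=x_1=\dots=x_N=1$. Let $Z_k$ be the total weight of the pairs with
support of size $k$.

Start from $\eta=(0,\dots,0)$, and carry out the following steps for $r=0,1,\dots,n-1$.
\begin{enumerate}[\bf1.]
\item Independently of the past, sample a pair $(\sigma,\tau)$ with support of size $k_r$,
with probability $\varphi(\sigma,\tau)/Z_{k_r}$.
\item Place $N$ points in generic position in $[0,\frac12]$. Give the $i$-th point from
the left the color $\eta_i$ and the velocity $\sigma_i$. The moving points, called
\emph{balls}, pass through other points and bounce off the two ends.
\begin{enumerate}[(a)]
\item When two points meet and the left one has the smaller color, they exchange colors
with probability $1-q$.
\item A bouncing ball reverses the sign of its color, with two exceptions. A positive
color at the left end is kept with probability $1-\gamma/\alpha$, and a negative color at
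the right end is kept with probability $1-\delta/\beta$.
\end{enumerate}
Stop at the first integer time when the color of each ball is $r$ times its velocity.
All points are then back at their initial positions.
\item For each ball $i$, replace its color by $(r+1)\tau_i$. The colors now form the
new $\eta$.
\end{enumerate}
We call Step 2 a \emph{billiard queue}. Its outcome is described by a finite sum
\eqref{eq:G}, which is a rational function of the rates. Thus the $r$-th round, multiplied
by $Z_{k_r}$, is an explicit matrix $\QQ_r$ (Definition \ref{def:Q}). This matrix makes
sense whether or not the numbers in Steps 1 and 2 are nonnegative.

\begin{theorem}\label{thm:ASEP}
Let $\lambda$ be arbitrary, $q\in[0,1)$, $\alpha,\beta>0$, and $\gamma,\delta\ge0$.
\begin{enumerate}[\rm(i)]
\item If $\alpha\beta\ne q^j\gamma\delta$ for all integers $j\ge0$, then the matrices
$\QQ_r$ are well defined, the numbers $Z_{k_r}$ are nonzero, and
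\begin{equation}\label{eq:main}
\pi_\lambda(\mu)=
\frac{\langle 0|\,\QQ_0\QQ_1\cdots\QQ_{n-1}\,|\mu\rangle}{Z_{k_0}Z_{k_1}\cdots Z_{k_{n-1}}},
\qquad \mu\in\Omega_\lambda .
\end{equation}
For the remaining rates, $\pi_\lambda(\mu)$ is the limit of the right-hand side.
\item Suppose that
\begin{equation}\label{eq:range}
0\le\alpha-\gamma\le1-q,\qquad 0\le\beta-\delta\le1-q,\qquad \alpha\beta>\gamma\delta .
\end{equation}
Then all weights in Steps 1 and 2 are nonnegative, the algorithm stops almost surely, and
its output has distribution $\pi_\lambda$.
\end{enumerate}
\end{theorem}

The range \eqref{eq:range} contains the point treated in \cite{MV26}. Already for
$\gamma=\delta=0$ it allows arbitrary reservoir densities $\alpha/(1-q)$ and
$1-\beta/(1-q)$ in $(0,1)$, so it meets all phases of the open ASEP. Outside
\eqref{eq:range}, formula \eqref{eq:main} is still finite and exact, but some of its terms
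may be negative. We do not obtain a positive formula there.

\medskip
Theorem \ref{thm:ASEP} is a specialization of Theorem \ref{thm:qKZ}, in which the matrices
$\QQ_r$ also depend on spectral parameters $x_1,\dots,x_N$ and a twist $p$. That theorem
says that $\langle0|\QQ_0\cdots\QQ_{n-1}$ satisfies an exchange relation at each bond and a
reflection relation at each end. It has three further consequences.
\begin{enumerate}[$\bullet$]
\item On a strip, we get stationary measures for inhomogeneous colored stochastic
six-vertex models and their fused versions (Section \ref{sub:strip}).
\item On the ring, the top-degree part in $x$ is stationary for the mASEP and for the
twisted cylinder operator of \cite[Section~3.1]{ANP25} (Section \ref{sub:ring}). In this
sense our theorem extends the twisted cylinder theorem of \cite{ANP25} by four boundary
parameters and a twist. We do not treat the $q$-Boson process or the systems on $\Z$ which
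are also studied there.
\item Summing over $\mu$ gives a column-by-column formula for the Koornwinder polynomial of
any shape, with all six parameters (Section \ref{sec:Koornwinder}). The one-column case is
the subject of \cite{CMW24}.
\end{enumerate}

The proof has two parts. First, the Yang--Baxter and reflection equations let us move a
Hecke generator through the billiard queue. After this, the exchange relations hold in a
distorted form at the sites occupied by balls. Second, a local computation shows that the
weights $\varphi$ undo the distortion.

\subsection{Related work}

The plan of adding colors layer by layer, and of moving $R$-matrices through a layer, comes
from \cite{PEM09} and \cite{ANP25}. We were led to $\QQ_r$ by joining two oppositely
directed queue columns of \cite{ANP25} into a double row in the sense of Sklyanin
\cite{Skl88}. Bufetov--Tian \cite{BT26} use double rows of queue vertices on the half-line,
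for a different boundary rule which only injects the strongest color.

The algebra behind $\varphi$ is that of \cite{DEHP93}, \cite{Uch08}. Placing a hidden layer
next to the visible one is an idea found in \cite{DS05}, \cite{BCY24}. Related
oscillator-valued matrices appear in Lazarescu--Pasquier \cite{LP14}, and in the matrix
product of Finn--Vanicat \cite{FV17} for Koornwinder polynomials of rectangular shape.

Defant \cite{Def24} connected billiards in affine Weyl groups with exclusion processes, for
a different purpose. The histories of our billiard are a form of positively folded alcove
walks \cite{Ram06}. Alcove walks also give formulas for nonsymmetric Koornwinder polynomials
\cite{RY11}, \cite{OS18}; see \cite{CGR26} for recent formulas. Through \cite{CGGW16}, these
determine $\pi_\lambda$ in principle. To our knowledge, the billiard queue, its composition
with the two-layer weights, and the resulting construction from independent rank-one
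objects are new.

\subsection{Outline}

Section \ref{sec:weights} introduces the local weights, and Section \ref{sec:billiard}
builds the billiard queue and the matrices $\QQ_r$. Section \ref{sec:stationarity} proves
the general stationarity theorem. Section \ref{sec:ASEP} deduces Theorem \ref{thm:ASEP}.
Sections \ref{sec:vertex} and \ref{sec:Koornwinder} treat vertex models, the ring, and
Koornwinder polynomials.

\section{Colored vertex weights and reflection equation}\label{sec:weights}

In this section we set up the local ingredients. The rates enter through
\begin{equation}\label{eq:params}
t_0=\frac\gamma\alpha,\qquad t_N=\frac\delta\beta,\qquad
u=\frac{1-q-\alpha+\gamma}{\alpha},\qquad v=\frac{1-q-\beta+\delta}{\beta},
\end{equation}
and we put $t_i=q$ for $0<i<N$. Condition \eqref{eq:range} says that $u,v\ge0$,
$t_0,t_N\in[0,1]$, and $t_0t_N<1$. We also use a parameter $p$, which equals $1$ in all
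probabilistic statements. Unless numerical values are specified, we work over the field
$\mathbb F=\mathbb Q(p,q,t_0,t_N,u,v)$. Matrices act on row vectors from the right.

\subsection{Vertex weights}

For $\eta\in\Z^N$ and $0<i<N$, let $s_i$ exchange $\eta_i$ and $\eta_{i+1}$. Let $s_0$ and
$s_N$ change the signs of $\eta_1$ and $\eta_N$, respectively. Set
\[
\theta_0(\eta)=-\eta_1,\qquad \theta_i(\eta)=\eta_i-\eta_{i+1}\quad(0<i<N),\qquad
\theta_N(\eta)=\eta_N .
\]
On each orbit $\Omega\subset\Z^N$ of the signed permutations, define matrices
$T_0,\dots,T_N$ by
\begin{equation}\label{eq:T}
\langle\eta|T_i=
\begin{cases}
\omega_i(\eta)\,\langle s_i\eta|, & \theta_i(\eta)\ge0,\\
t_i\,\omega_i(\eta)\,\langle s_i\eta|+(1-t_i)\,\langle\eta|, & \theta_i(\eta)<0,
\end{cases}
\end{equation}
where $\omega_N(\eta)=p^{-\eta_N}$ and $\omega_i=1$ for $i<N$. At $p=1$ all row sums equal
one, and the generator of the open mASEP is
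\begin{equation}\label{eq:generator}
\mathfrak M=\alpha(T_0-1)+\sum_{i=1}^{N-1}(T_i-1)+\beta(T_N-1).
\end{equation}

Let $W$ be the affine Weyl group of type $\widetilde C_N$. We realize it as the group
generated by the reflections in the walls of the alcove
\[
\mathcal A=\{z\in\mathbb R^N: 0<z_1<\dots<z_N<\tfrac12\}.
\]
Wall $0$ is $z_1=0$, wall $i$ is $z_i=z_{i+1}$, and wall $N$ is $z_N=\frac12$. The
reflection $\mathsf s_i$ in wall $i$ has linear part $s_i$. The reflecting hyperplanes are
$2z_i\in\Z$ and $z_i\pm z_j\in\Z$, and $W$ contains the translation $\mathsf t_\sigma$ by
each $\sigma\in\Z^N$. We use the standard facts about alcoves from \cite[Chapter~4]{Hum90}.

\begin{lemma}\label{lem:Hecke}
The matrices $T_i$ satisfy $(T_i-1)(T_i+t_i)=0$ and the braid relations of $W$.
\end{lemma}
\begin{proof}
This is standard; we recall the reason. The quadratic relation is a $2\times2$ computation.
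Let $p=1$ and $N\ge2$ (there are no braid relations for $N=1$). Any two forms
$\theta_i,\theta_j$ make up a simple system of rank two. So each orbit of
$\langle s_i,s_j\rangle$ has a unique point with $\theta_i,\theta_j\ge0$, and its stabilizer
is parabolic. On this orbit, \eqref{eq:T} is the action of the rank-two Hecke algebra in the
module induced from the character $T\mapsto1$ of the parabolic subalgebra. Hence the braid
relation holds. For general $p$, conjugation by the diagonal matrix
$p^{(\eta_1+\dots+\eta_N)/2}$ removes $p$ from $T_N$ and fixes $T_1,\dots,T_{N-1}$. Finally,
$T_0$ and $T_N$ act at different sites.
\end{proof}

The braid relations of lengths three and four are the constant Yang--Baxter and reflection
equations. They imply that $T_w=T_{i_1}\cdots T_{i_\ell}$ is the same for all reduced words
$w=\mathsf s_{i_1}\cdots\mathsf s_{i_\ell}$.

\subsection{Exchange and reflection relations}

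On spectral parameters $x=(x_1,\dots,x_N)$, let $s_i$ exchange $x_i$ and $x_{i+1}$ for
$0<i<N$. Let $s_0$ replace $x_1$ by $1/x_1$, and let $s_N$ replace $x_N$ by $p/x_N$. Put
\[
c_0=\frac{1-x_1^2}{1+ux_1-t_0x_1^2},\qquad
c_i=\frac{x_i-x_{i+1}}{x_i-qx_{i+1}},\qquad
c_N=\frac{x_N^2-p}{x_N^2+vx_N-pt_N},
\]
and define
\[
R_i(x)=1+c_i(x)(T_i-1),\qquad (\D_if)(x)=f(x)-\frac{f(x)-f(s_ix)}{c_i(x)} .
\]
For $0<i<N$, the matrix $R_i$ is the colored stochastic $R$-matrix, and $R_0,R_N$ are
boundary $K$-matrices. The operators $\D_i$ preserve Laurent polynomials. From
$c_i(x)^{-1}+c_i(s_ix)^{-1}=1+t_i$ we get
\begin{equation}\label{eq:quadratic}
\D_i^2=(1-t_i)\D_i+t_i .
\end{equation}

\begin{definition}
A row vector $F=(F_\eta(x))_{\eta\in\Omega}$ of Laurent polynomials satisfies the
\emph{exchange and reflection relations} if
\begin{equation}\label{eq:qKZ}
\D_iF=F\,T_i,\qquad\text{equivalently,}\qquad F(s_ix)=F(x)R_i(x),\qquad 0\le i\le N.
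\end{equation}
\end{definition}
Up to a change of notation, these are the boundary quantum Knizhnik--Zamolodchikov equations
considered in \cite{Can17}, \cite{CGGW16}.

\subsection{Two-layer weights}

Consider the algebra with generators $\oa,\od,\ee$ and relations
\begin{equation}\label{eq:osc}
\od\ee=q\,\ee\od+1-q,\qquad \od\oa=q\,\oa\od,\qquad \oa\ee=q\,\ee\oa .
\end{equation}

\begin{lemma}\label{lem:functional}
Fix $r\ge0$, and put $\tilde v=p^rv$ and $\tilde t=p^{2r+1}t_N$. There is a unique linear
functional $\langle\cdot\rangle_r$ on this algebra such that $\langle\oa^m\rangle_r=1$ for
all $m\ge0$ and, for all $w$,
\begin{equation}\label{eq:boundary}
\langle(\ee-u-t_0\od)\,w\rangle_r=0,\qquad
\langle w\,(\od-\tilde v-\tilde t\ee)\rangle_r=0 .
\end{equation}
Its value on a word is a polynomial divided by factors $1-q^jt_0\tilde t$, $j\ge0$. These
values are nonnegative when $p=1$ and \eqref{eq:range} holds.
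\end{lemma}
\begin{proof}
By \eqref{eq:osc}, a word with $m$ letters $\oa$ is a combination of the words
$\ee^i\oa^m\od^j$. The coefficients are polynomials in $q$, nonnegative on $[0,1]$. For
$M_{i,j}=\langle\ee^i\oa^m\od^j\rangle_r$, relations \eqref{eq:boundary} give
\begin{equation}\label{eq:moments}
\begin{split}
M_{i+1,j}-t_0q^{i+m}M_{i,j+1}&=uM_{i,j}+t_0(1-q^i)M_{i-1,j},\\
M_{i,j+1}-\tilde t q^{j+m}M_{i+1,j}&=\tilde vM_{i,j}+\tilde t(1-q^j)M_{i,j-1}.
\end{split}
\end{equation}
This system for $M_{i+1,j},M_{i,j+1}$ has determinant $1-t_0\tilde tq^{i+j+2m}$. Its inverse
matrix is nonnegative when $p=1$ and \eqref{eq:range} holds. Induction on $i+j$ gives
everything except existence.

For existence, fix $q\in(0,1)$ and use the representation on basis vectors $|h\rangle$,
$h\ge0$, given by
\[
\od|h\rangle=(1-q^h)|h-1\rangle,\qquad \ee|h\rangle=|h+1\rangle,\qquad
\oa|h\rangle=q^h|h\rangle .
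\]
Set $\langle U|=\sum_hU_h\langle h|$ and $|V\rangle=\sum_h V_h|h\rangle/(q;q)_h$, where
$(q;q)_h=\prod_{j=1}^h(1-q^j)$, $U_0=V_0=1$, and
\[
U_{h+1}=uU_h+t_0(1-q^h)U_{h-1},\qquad V_{h+1}=\tilde vV_h+\tilde t(1-q^h)V_{h-1}.
\]
Then $\langle U|(\ee-u-t_0\od)=0$ and $(\od-\tilde v-\tilde t\ee)|V\rangle=0$. If
$|u|,|\tilde v|\le\epsilon/2$ and $|t_0|,|\tilde t|\le\epsilon^2/2$, then
$|U_h|,|V_h|\le\epsilon^h$. So for small $\epsilon$ the ratio
$\langle U|w|V\rangle/\langle U|\oa^m|V\rangle$, for words $w$ with $m$ letters $\oa$, is
well defined and has the required properties. The rational functions computed from
\eqref{eq:moments} therefore satisfy all the required linear relations on a Zariski dense
set of parameters, and hence identically.
\end{proof}

For $\sigma,\tau\in\{-1,0,1\}^N$ with the same support, define
\begin{equation}\label{eq:phi}
\varphi_r(\sigma,\tau;x)=
\bigl\langle L_{x_1}(\sigma_1,\tau_1)\cdots L_{x_N}(\sigma_N,\tau_N)\bigr\rangle_r ,
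\end{equation}
where
\[
L_x(+,+)=x,\quad L_x(-,-)=x^{-1},\quad L_x(+,-)=\ee,\quad L_x(-,+)=\od,\quad L_x(0,0)=\oa .
\]
At $p=1$ this weight does not depend on $r$. In that case $Z_k(x)$ denotes its sum over all
pairs with support of size $k$, and $Z_k=Z_k(1,\dots,1)$.

\section{Billiard queues}\label{sec:billiard}

In this section we turn Step 2 of the algorithm into an explicit matrix, and show that it
intertwines the matrices $T_i$.

\subsection{Billiard vertex model}

Fix $\sigma\in\Z^N$ and a generic $z\in\mathcal A$. Start $N$ points at $z_1,\dots,z_N$ with
velocities $\sigma_1,\dots,\sigma_N$. They pass through each other and bounce at $0$ and
$\frac12$. Their positions, listed from left to right, trace a billiard trajectory in
$\mathcal A$. With current velocity $\sigma'$, this trajectory can hit wall $i$ only if
$\theta_i(\sigma')>0$, and it leaves with velocity $s_i\sigma'$.

Let $i_1,\dots,i_\ell$ be the walls hit up to time $1$. The trajectory unfolds to the segment
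from $z$ to $z+\sigma$, which crosses each hyperplane at most once. Hence
$\mathsf t_\sigma=\mathsf s_{i_1}\cdots\mathsf s_{i_\ell}$ is a reduced word, of length
\begin{equation}\label{eq:length}
\ell=2\sum_i|\sigma_i|+\sum_{i<j}\bigl(|\sigma_i-\sigma_j|+|\sigma_i+\sigma_j|\bigr).
\end{equation}
We set
\[
Y_\sigma=T_{i_1}\cdots T_{i_\ell}=T_{\mathsf t_\sigma}.
\]
This is the transfer matrix of a vertex model whose lines are the space-time paths of the
points, with the weights \eqref{eq:T} at crossings and bounces. By Lemma \ref{lem:Hecke}, it
does not depend on $z$.

\begin{lemma}\label{lem:YT}
If $\theta_i(\sigma)\ge0$, then $Y_\sigma T_i=T_iY_{s_i\sigma}$.
\end{lemma}
\begin{proof}
In $W$ we have $\mathsf t_\sigma\mathsf s_i=\mathsf s_i\mathsf t_{s_i\sigma}$, and both
translations have the same length $\ell$ by \eqref{eq:length}. If $\theta_i(\sigma)>0$, then
wall $i$ separates $\mathcal A$ from $\mathcal A+\sigma$. So $\mathsf t_\sigma=\mathsf s_iw$
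and $\mathsf t_{s_i\sigma}=w\mathsf s_i$, where $w$ has length $\ell-1$. Both sides of the
claim then equal $T_iT_wT_i$. If $\theta_i(\sigma)=0$, then $s_i\sigma=\sigma$ and wall $i$
does not separate these alcoves. So $w=\mathsf s_i\mathsf t_\sigma=\mathsf t_\sigma\mathsf s_i$
has length $\ell+1$, and both sides equal $T_w$.
\end{proof}

\begin{lemma}\label{lem:triangular}
Write $\sigma\cdot\eta=\sum_i\sigma_i\eta_i$.
\begin{enumerate}[\rm(i)]
\item If $\eta'\ne\eta$ and $Y_\sigma(\eta,\eta')\ne0$, then $\sigma\cdot\eta'>\sigma\cdot\eta$.
\item The entry $Y_\sigma(\eta,\eta)$ is $p^{-\sigma\cdot\eta}$ times a monomial in $q,t_0,t_N$.
\item If $\eta$ maximizes $\sigma\cdot\eta$ on $\Omega$, then
$\langle\eta|Y_\sigma=p^{-\sigma\cdot\eta}\langle\eta|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Follow the current velocities $\sigma'$ and colors $\eta'$. At wall $i$, formula
\eqref{eq:T} allows a \emph{pass} $(\sigma',\eta')\to(s_i\sigma',s_i\eta')$. When
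$\theta_i(\eta')<0$, it also allows a \emph{fold} $(\sigma',\eta')\to(s_i\sigma',\eta')$. A
pass preserves $\sigma'\cdot\eta'$. A fold increases it by a positive multiple of
$-\theta_i(\sigma')\theta_i(\eta')>0$. The unique history without folds ends at $\eta$,
because $\mathsf t_\sigma$ has trivial linear part. This proves (i), and shows that
$Y_\sigma(\eta,\eta)$ is the weight of that history.

In this history the $j$-th point hits the right end $|\sigma_j|$ times, each time with color
$\operatorname{sgn}(\sigma_j)\eta_j$. This gives the factor $p^{-\sigma\cdot\eta}$. There is
also a factor $t_i$ for each collision with $\theta_i(\eta')<0$, which proves (ii). In (iii)
there is no such collision, since a fold would exceed the maximum.
\end{proof}

\subsection{Queue kernel}

Fix $r\ge0$ and $k\ge1$. Let $\Omega\subset\{-r,\dots,r\}^N$ be an orbit whose elements have
at least $k$ entries of absolute value $r$. Let $\sigma\in\{-1,0,1\}^N$ have $k$ nonzero
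entries, so that there are $k$ balls. Call $\eta\in\Omega$ \emph{$\sigma$-settled} if
$\eta_j=r\sigma_j$ for each ball $j$. These are exactly the configurations at which
$\sigma\cdot\eta$ takes its maximal value $rk$.

Put $\widehat Y_\sigma=p^{rk}Y_\sigma$. By Lemma \ref{lem:triangular}(iii),
$\langle\eta|\widehat Y_\sigma=\langle\eta|$ for settled $\eta$.

\begin{lemma}\label{lem:diagonal}
If $\eta$ is not $\sigma$-settled, then
$\widehat Y_\sigma(\eta,\eta)=p^{\,rk-\sigma\cdot\eta}q^{a}(t_0t_N)^{b}$, where $a\ge0$,
$b=\#\{j:\sigma_j\eta_j<0\}$, and $a+b\ge1$.
\end{lemma}
\begin{proof}
In the history without folds, ball $j$ has color $\sigma_j\eta_j$ while moving right, and
$-\sigma_j\eta_j$ while moving left. It hits each end once, and collects $t_0t_N$ exactly
when $\sigma_j\eta_j<0$. Suppose that $b=0$. Then some ball has $|\eta_j|<r$, so some resting
point has color $\pm r$. The ball passes this point once in each direction, and one of the
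two passes contributes a factor $q$.
\end{proof}

\begin{definition}
The \emph{queue kernel} is the matrix on $\Omega$ with entries
\begin{equation}\label{eq:G}
G_\sigma(\eta,\eta')=\sum_{l\ge0}\ \sum_{\eta=\eta^0,\dots,\eta^l=\eta'}\
\prod_{j=0}^{l-1}\frac{\widehat Y_\sigma(\eta^j,\eta^{j+1})}{1-\widehat Y_\sigma(\eta^j,\eta^j)} .
\end{equation}
The sum runs over the finitely many sequences in $\Omega$ with
$\sigma\cdot\eta^0<\dots<\sigma\cdot\eta^l=rk$. In particular, it vanishes unless $\eta'$ is
$\sigma$-settled.
\end{definition}

List the unsettled configurations first, in increasing order of $\sigma\cdot\eta$. Then
\[
\widehat Y_\sigma=\begin{pmatrix}A&B\\0&1\end{pmatrix},\qquad
G_\sigma=\begin{pmatrix}0&(1-A)^{-1}B\\0&1\end{pmatrix},
\]
where $A$ is upper triangular. By Lemma \ref{lem:diagonal},
\begin{equation}\label{eq:limit}
G_\sigma=\lim_{M\to\infty}\widehat Y_\sigma^{\,M}
\qquad\text{if } p\in(0,1],\ q\in[0,1),\ t_0,t_N\in[0,1],\ t_0t_N<1 .
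\end{equation}
If moreover $p=1$, then $Y_\sigma$ is the transition matrix of Step 2 over one unit of time.
So Step 2 stops almost surely, and $G_\sigma(\eta,\cdot)$ is the law of its outcome. By
rationality, the row sums of $G_\sigma$ equal one identically at $p=1$.

\begin{proposition}\label{prop:GT}
Put $\varepsilon_N=p^r$, and $\varepsilon_i=1$ for $i<N$.
\begin{enumerate}[\rm(i)]
\item If $\theta_i(\sigma)\ge0$, then $G_\sigma T_i=T_iG_{s_i\sigma}$.
\item Suppose that $\theta_i(\sigma)>0$, or that $0<i<N$ and $\sigma_i=\sigma_{i+1}\ne0$. Then
$\langle\eta|T_i=\varepsilon_i^{-1}\langle s_i\eta|$ for each $\sigma$-settled $\eta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Lemma \ref{lem:YT} gives $\widehat Y_\sigma^{\,M}T_i=T_i\widehat Y_{s_i\sigma}^{\,M}$. By
\eqref{eq:limit}, claim (i) holds on an open set of parameters, and hence over $\mathbb F$.
In a settled configuration, balls moving right have the largest color $r$, and balls moving
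left have the smallest color $-r$. So $\theta_i(\eta)\ge0$ in (ii), and $\eta_N=r$ if $i=N$.
\end{proof}

\subsection{Serving the balls one at a time}

The balls can also be launched one after another, in any order, with each ball removed once
it has settled. We use this to control the denominators in \eqref{eq:G}.

A settled configuration $\eta'$ is determined by the word $\zeta$ of its $N-k$ resting
colors. Write $g_\sigma(\eta,\zeta)=G_\sigma(\eta,\eta')$. For a ball $j$, let $\sigma^{(j)}$
be obtained from $\sigma$ by setting all other entries to zero. Let $\sigma\setminus j$ be
obtained by deleting the $j$-th entry.

\begin{proposition}\label{prop:sequential}
If $k\ge2$, then $g_\sigma=g_{\sigma^{(j)}}\,g_{\sigma\setminus j}$, where the last kernel is
taken on $N-1$ sites with the same $r$ and the same boundary parameters. Consequently, the
entries of $G_\sigma$ are polynomials in $p^{\pm1},q,t_0,t_N$ divided by factors of the forms
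$1-p^aq^{b+1}$ and $1-p^aq^bt_0t_N$, with $a,b\ge0$.
\end{proposition}
\begin{proof}
We may assume that \eqref{eq:limit} applies. Under the hypothesis of Proposition
\ref{prop:GT}(ii), the map $s_i$ does not change the resting word, and so
\begin{equation}\label{eq:harmonic}
g_\sigma=\varepsilon_i\,T_i\,g_{s_i\sigma}.
\end{equation}
Take the sequence of walls hit by the one-ball billiard with velocity $\sigma^{(j)}$, and
apply the corresponding reflections to $\sigma$. At each step the marked entry is a $+1$
moving right or a $-1$ moving left, so \eqref{eq:harmonic} applies. The whole sequence
returns $\sigma$ to itself. Therefore $g_\sigma=\widehat Y_{\sigma^{(j)}}g_\sigma$, and
iterating gives $g_\sigma=G_{\sigma^{(j)}}g_\sigma$.

Now suppose that $\eta_j=r\sigma_j$. In the billiard with velocity $\sigma$, every collision
of ball $j$ is then a pass. The total weight of these collisions per unit of time is $p^{-r}$,
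which cancels one factor $p^r$ in $\widehat Y_\sigma$. Erasing the path of this ball gives
$g_\sigma(\eta,\cdot)=g_{\sigma\setminus j}(\eta\setminus j,\cdot)$. This proves the
factorization. The last claim follows by induction from Lemma \ref{lem:diagonal} with $k=1$.
\end{proof}

\subsection{Queue transfer matrix on the interval}

Let $\Omega_r$ be the set of signed permutations of $\lambda^{(r)}=(\min(\lambda_i,r))_{i=1}^N$.
Thus $\Omega_0=\{0\}$ and $\Omega_n=\Omega_\lambda$. For $r<n$, the elements of $\Omega_r$
have at least $k_r$ entries of absolute value $r$, so the kernels $G_\sigma$ with $k_r$ balls
are defined on $\Omega_r$.

For $\mu\in\Omega_{r+1}$, let $\tau(\mu)_i=\pm1$ if $\mu_i=\pm(r+1)$, and let $\tau(\mu)_i=0$
otherwise. If $\sigma\in\{-1,0,1\}^N$ has the same support as $\tau(\mu)$, let $\mu^\sigma$ be
obtained from $\mu$ by replacing each $\mu_i$ on this support by $r\sigma_i$. For fixed
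$\sigma$ and $\tau$, the map $\mu\mapsto\mu^\sigma$ is a bijection from
$\{\mu:\tau(\mu)=\tau\}$ onto the $\sigma$-settled elements of $\Omega_r$.

\begin{definition}\label{def:Q}
For $0\le r<n$, the \emph{queue transfer matrix} $\QQ_r(x)$ has the entries
\[
\langle\eta|\QQ_r(x)|\mu\rangle=\sum_\sigma G_\sigma(\eta,\mu^\sigma)\,\varphi_r(\sigma,\tau(\mu);x),
\qquad \eta\in\Omega_r,\quad\mu\in\Omega_{r+1},
\]
where $\sigma$ runs over the $2^{k_r}$ sign vectors with the same support as $\tau(\mu)$. We set
\[
F^\lambda(x)=\langle0|\,\QQ_0(x)\QQ_1(x)\cdots\QQ_{n-1}(x).
\]
In Theorem \ref{thm:ASEP}, $\QQ_r$ is the value of $\QQ_r(x)$ at $p=1$ and $x=(1,\dots,1)$.
\end{definition}

At $p=1$, each row of $\QQ_r(x)$ sums to $Z_{k_r}(x)$, since each row of $G_\sigma$ sums to
one. Hence
\begin{equation}\label{eq:sum}
\sum_\mu F^\lambda_\mu(x)=\prod_{r=0}^{n-1}Z_{k_r}(x)\qquad\text{at }p=1 .
\end{equation}

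\section{Stationarity of the billiard queue model}\label{sec:stationarity}

In this section we prove the general statement from which all our applications follow. It is
an identity over $\mathbb F$, so no positivity is assumed.

\begin{theorem}\label{thm:qKZ}
If a vector $F$ on $\Omega_r$ satisfies the exchange and reflection relations
\eqref{eq:qKZ}, then so does the vector $F^+=F\,\QQ_r(x)$ on $\Omega_{r+1}$. In particular,
$F^\lambda$ satisfies \eqref{eq:qKZ} for every partition $\lambda$.
\end{theorem}
\begin{proof}
The constant $1$ on $\Omega_0$ satisfies \eqref{eq:qKZ}, so only the first claim needs a proof.

\smallskip\noindent
\textbf{Step 1. Passing through the billiard.}
For $\xi\in\Omega_{r+1}$, put $\sigma=\tau(\xi)$ and $H_\xi=(FG_\sigma)_{\xi-\sigma}$. The
kernels do not depend on $x$. So if $\theta_i(\sigma)\ge0$, then Proposition \ref{prop:GT}(i)
gives
\begin{equation}\label{eq:step1}
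\D_i(FG_{s_i\sigma})=F\,T_i\,G_{s_i\sigma}=(FG_\sigma)\,T_i .
\end{equation}
The vector $FG_\sigma$ is supported on $\sigma$-settled configurations. If
$\theta_i(\sigma)=0$, then the shift $\eta\mapsto\eta+\sigma$ commutes with $s_i$ and
preserves $\theta_i$ and $\omega_i$. Therefore
\begin{equation}\label{eq:H1}
\D_iH_\xi=(HT_i)_\xi\qquad\text{if }\theta_i(\tau(\xi))=0 .
\end{equation}
If $\theta_i(\sigma)>0$, we combine \eqref{eq:step1} with Proposition \ref{prop:GT}(ii), and
then use \eqref{eq:quadratic}. This gives
\begin{equation}\label{eq:H2}
\D_iH_{s_i\xi}=\varepsilon_i^{-1}H_\xi,\qquad
\D_iH_\xi=(1-t_i)H_\xi+t_i\varepsilon_iH_{s_i\xi}\qquad\text{if }\theta_i(\tau(\xi))>0 .
\end{equation}
These are the distorted relations: compared with \eqref{eq:qKZ}, the term with $1-t_i$ appears
in the other equation of the pair.

\smallskip\noindent
\textbf{Step 2. Reduction to local identities.}
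From now on, $\pm$ stands for the colors $\pm(r+1)$, and $j,l$ stand for colors in
$\{-r,\dots,r\}$. Extend the notation by $L_x(j,j)=\oa$, with all unlisted entries zero. Then
\begin{equation}\label{eq:Fplus}
F^+_\mu=\sum_{\xi\in\Omega_{r+1}}H_\xi\,
\bigl\langle L_{x_1}(\xi_1,\mu_1)\cdots L_{x_N}(\xi_N,\mu_N)\bigr\rangle_r .
\end{equation}
It is enough to prove
\begin{equation}\label{eq:target}
\D_iF^+_\mu=
\begin{cases}
F^+_\mu,&\theta_i(\mu)=0,\\
t_i\,\omega_i(\mu)^{-1}F^+_{s_i\mu},&\theta_i(\mu)>0.
\end{cases}
\end{equation}
Indeed, the components of \eqref{eq:qKZ} with $\theta_i<0$ follow by applying $\D_i$ to the
second line, using \eqref{eq:quadratic}, and dividing by $t_i$.

Fix the entries of $\xi$ and $\mu$ away from the one or two sites at wall $i$. The factors $L$
at those other sites do not involve the variables on which $\D_i$ acts. So it suffices to
check \eqref{eq:target} for the algebra-valued sums over the remaining entries of $\xi$. We
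denote these sums by $f$, and display only the entries at wall $i$.

\smallskip\noindent
\textbf{Step 3. The bulk.}
Let $0<i<N$, and write $x=x_i$, $y=x_{i+1}$, $\D=\D_i$. For Laurent polynomials $m(x,y)$
and $h$, the definition of $\D$ gives
\[
\D(mh)=m(y,x)\,\D h-(1-q)\,y\,\frac{m(x,y)-m(y,x)}{x-y}\,h .
\]
Let $(a,b)$ be one of the pairs $(+,j)$, $(j,-)$, $(+,-)$, $(+,+)$, $(-,-)$. By
\eqref{eq:H1} and \eqref{eq:H2}, we have $\D H_{ba}=H_{ab}$ and
$\D H_{ab}=(1-q)H_{ab}+qH_{ba}$. Hence
\begin{equation}\label{eq:local}
\begin{aligned}
\D(xH_{ab})&=q\,yH_{ba},&
\D(yH_{ba})&=xH_{ab}+(1-q)\,yH_{ba},\\
\D(y^{-1}H_{ab})&=q\,x^{-1}H_{ba},&\qquad
\D(xy^{-1}H_{ab})&=q\,x^{-1}yH_{ba}-(1-q)H_{ab}.
\end{aligned}
\end{equation}

For two small colors we have $f_{jl}=H_{jl}\,\oa^2$, and the claim is \eqref{eq:H1}. For
exactly one small color,
\begin{align*}
f_{+j}&=xH_{+j}\,\oa+H_{-j}\,\od\oa,& f_{j+}&=yH_{j+}\,\oa+H_{j-}\,\oa\od,\\
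f_{j-}&=y^{-1}H_{j-}\,\oa+H_{j+}\,\oa\ee,& f_{-j}&=x^{-1}H_{-j}\,\oa+H_{+j}\,\ee\oa .
\end{align*}
From \eqref{eq:local} and \eqref{eq:osc} we obtain
\[
\D f_{+j}=qyH_{j+}\,\oa+H_{j-}\,\od\oa=qf_{j+},\qquad
\D f_{j-}=qx^{-1}H_{-j}\,\oa+H_{+j}\,\oa\ee=qf_{-j}.
\]
For opposite large colors,
\begin{align*}
f_{+-}&=xH_{++}\,\ee+xy^{-1}H_{+-}+H_{-+}\,\od\ee+y^{-1}H_{--}\,\od,\\
f_{-+}&=yH_{++}\,\ee+x^{-1}yH_{-+}+H_{+-}\,\ee\od+x^{-1}H_{--}\,\od,
\end{align*}
and therefore
\[
\D f_{+-}-qf_{-+}=H_{+-}\bigl(\od\ee-q\,\ee\od-(1-q)\bigr)=0 .
\]
For equal large colors, put $S=xH_{+-}+yH_{-+}$, so that $\D S=S$ by \eqref{eq:local}. Then
\[
f_{++}=xyH_{++}+S\,\od+H_{--}\,\od^2,\qquad
f_{--}=H_{++}\,\ee^2+(xy)^{-1}\bigl(S\,\ee+H_{--}\bigr)
\]
are both fixed by $\D$. This proves \eqref{eq:target} for $0<i<N$.

\smallskip\noindent
\textbf{Step 4. The two ends.}
At an end site with spectral parameter $x$, the local sums are
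\[
f_j=H_j\,\oa,\qquad f_+=xH_++H_-\,\od,\qquad f_-=x^{-1}H_-+H_+\,\ee .
\]
Small colors are again covered by \eqref{eq:H1}. At the right end, the definition of $\D_N$
gives
\[
\D_N(xh)=px^{-1}(\D_N-1+t_N)h-vh .
\]
By \eqref{eq:H2}, $\D_NH_-=p^{-r}H_+$ and $(\D_N-1+t_N)H_+=t_Np^rH_-$. Thus
\[
\D_Nf_+-t_Np^{r+1}f_-=p^{-r}H_+\bigl(\od-p^rv-p^{2r+1}t_N\ee\bigr).
\]
This is the last factor inside $\langle\cdot\rangle_r$ in \eqref{eq:Fplus}, so it contributes
zero by \eqref{eq:boundary}. At the left end,
\[
\D_0(x^{-1}h)=x(\D_0-1+t_0)h-uh .
\]
By \eqref{eq:H2}, $\D_0H_+=H_-$ and $(\D_0-1+t_0)H_-=t_0H_+$. Thus
\[
\D_0f_--t_0f_+=H_-\bigl(\ee-u-t_0\od\bigr).
\]
This is the first factor inside $\langle\cdot\rangle_r$, so it also contributes zero. All
cases of \eqref{eq:target} are now checked.
\end{proof}

\section{Multi-species open ASEP from billiard queues}\label{sec:ASEP}

In this section we set $p=1$ and send all spectral parameters to $1$.

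\begin{proof}[Proof of Theorem \ref{thm:ASEP}]
We first recall why the chain is irreducible, including at $q=0$. Each move
$\eta\to s_i\eta$ with $\theta_i(\eta)>0$ has positive rate. Start a billiard with velocity
$\eta$ close to an interior point of wall $i$. Its velocity changes only by such moves, the
given one comes first, and the velocity is $\eta$ again at time $1$. So each of these moves
can be undone by further moves. Since the $s_i$ generate all signed permutations, the chain
is irreducible. In particular, $\pi_\lambda$ is continuous in the rates, and the last sentence
of (i) follows from \eqref{eq:main}.

Assume that $q^jt_0t_N\ne1$ for all $j\ge0$. By Lemma \ref{lem:functional} and Proposition
\ref{prop:sequential}, the entries of $\QQ_r(x)$ are regular at $p=1$ and at the values
\eqref{eq:params}. So Theorem \ref{thm:qKZ} applies to $F=F^\lambda$ at these values. Write
\eqref{eq:qKZ} as
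\[
F(x)(T_i-1)=-\frac{F(x)-F(s_ix)}{c_i(x)},
\]
and let $x\to(1,\dots,1)$. Note that $\alpha(1+u-t_0)=\beta(1+v-t_N)=1-q$. With
$\partial_i=\partial/\partial x_i$, we get at $x=(1,\dots,1)$
\begin{align*}
\alpha F(T_0-1)&=(1-q)\,\partial_1F,\\
F(T_i-1)&=(1-q)(\partial_{i+1}F-\partial_iF),\qquad 0<i<N,\\
\beta F(T_N-1)&=-(1-q)\,\partial_NF .
\end{align*}
The right-hand sides add up to zero, so $F\,\mathfrak M=0$ by \eqref{eq:generator}. Thus
$F^\lambda(1,\dots,1)$ is a multiple of $\pi_\lambda$. By \eqref{eq:sum}, the multiple is
$\prod_rZ_{k_r}$.

It remains to show that $Z_k\ne0$. Put $X_+=1+\od$, $X_-=1+\ee$, and $X_0=\oa$. Applied to the
partition $(1^k,0^{N-k})$, the previous paragraph gives
\[
\langle X_{\tau_1}\cdots X_{\tau_N}\rangle_0=Z_k\,\pi_{(1^k,0^{N-k})}(\tau).
\]
By \eqref{eq:boundary}, a linear combination of the left-hand sides equals
\[
\bigl\langle(X_--t_0X_+)^k\,\oa^{N-k}\bigr\rangle_0=(1+u-t_0)^k=\Bigl(\frac{1-q}{\alpha}\Bigr)^k\ne0 .
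\]
Hence $Z_k\ne0$, which proves (i).

Under \eqref{eq:range}, the weights $\varphi$ are nonnegative by Lemma \ref{lem:functional}.
By \eqref{eq:limit}, Step 2 of the algorithm stops almost surely and has transition matrix
$G_\sigma$. So the $r$-th round has transition matrix $\QQ_r/Z_{k_r}$, and (ii) follows
from (i).
\end{proof}

\begin{remark}[An example]
Let $\lambda=(2,1)$, $\gamma=\delta=0$, and $\alpha=\beta=1-q$, so that $u=v=t_0=t_N=0$. The
first round gives weight $2-q$ to $(1,-1)$, and weight $1$ to the other three configurations.
In the second round only pairs with $\sigma=\tau$ contribute, each with weight $1$. Take
$\sigma=(1,0)$. The billiard leaves the resting color equal to $1$ with probability $1$ from
$(1,1)$, with probability $q$ from $(-1,1)$, and never otherwise. So $(2,1)$ gets weight
$1+q$. In the same way, we find
\[
\begin{array}{c|cccc}
\mu&(2,1),\ (-1,-2)&(2,-1),\ (1,-2)&(-2,1),\ (-1,2)&(-2,-1),\ (1,2)\\\hline
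F^\lambda_\mu&1+q&4-2q&2&3-q
\end{array}
\]
The total is $4(5-q)=Z_1Z_2$, and the balance equations can be checked by hand.
\end{remark}

\begin{remark}
For $q=\gamma=\delta=0$ and $\alpha=\beta=1$, each weight $\varphi$ is $0$ or $1$, and the
billiard queue is deterministic. Then $\pi_\lambda(\mu)$ is proportional to the number of
tuples of rank-one objects of weight $1$ which produce $\mu$. This is a formula of the same
kind as in \cite{MV26}. We have not checked whether the two projection maps agree.
\end{remark}

\section{Stationarity on a strip and on the ring}\label{sec:vertex}

Here we keep the spectral parameters, set $p=1$, and assume that $q^jt_0t_N\ne1$ for all
$j\ge0$.

\subsection{Colored six-vertex models on a strip}\label{sub:strip}

\begin{corollary}\label{cor:strip}
Let $x^0=x$ and $x^j=s_{i_j}x^{j-1}$ for $1\le j\le l$. Suppose that $x^l=x$, and that no
factor of
\[
\mathfrak T=R_{i_1}(x^0)\,R_{i_2}(x^1)\cdots R_{i_l}(x^{l-1})
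\]
has a pole. Then $F^\lambda(x)\,\mathfrak T=F^\lambda(x)$.
\end{corollary}
\begin{proof}
Apply the second form of \eqref{eq:qKZ} $l$ times.
\end{proof}

The sequence $1,2,\dots,N,N-1,\dots,0$ satisfies $x^l=x$ for every $x$. It carries $x_1$ to the
right end and back, and gives the open counterpart of the twisted cylinder operator.

For another example, take $x=(z^{-1},z,z^{-1},\dots)$ with $z>1$. Use all even indices and then
all odd ones. The coefficients $c_i$ which occur are
\[
\frac{z^2-1}{z^2+uz-t_0},\qquad\frac{z^2-1}{z^2-q},\qquad\frac{z^2-1}{z^2+vz-t_N}.
\]
Under \eqref{eq:range} they lie in $(0,1]$. Then $\mathfrak T$ is the Markov operator of the
colored stochastic six-vertex model on a strip, and $F^\lambda(x)/\prod_rZ_{k_r}(x)$ is a
stationary distribution for it. The single-color model was solved by Yang \cite{Yan24}.

\begin{remark}[Higher spin]
Let $q>0$. Suppose that the sites are split into blocks, with $x_i=qx_{i+1}$ inside each block.
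On these bonds \eqref{eq:qKZ} gives $F^\lambda T_i=F^\lambda$, that is,
$F^\lambda_\mu=qF^\lambda_{s_i\mu}$ for $\mu_i>\mu_{i+1}$. So, given the multiset of colors in
each block, their order is $q$-exchangeable. The fused version of $\mathfrak T$ chooses a
$q$-exchangeable order, applies $\mathfrak T$, and forgets the order. By Corollary
\ref{cor:strip}, it fixes the vector obtained by summing $F^\lambda(x)$ over the orders inside
the blocks.
\end{remark}

\subsection{Degeneration to the ring}\label{sub:ring}

Let $N\ge2$ and $|\lambda|=\sum_i\lambda_i$. Denote by $e_k$ the elementary symmetric
polynomials.

\begin{corollary}\label{cor:ring}
Let $F^{\mathrm{top}}$ be the homogeneous part of $F^\lambda$ of degree $|\lambda|$. It is
supported on the unsigned permutations of $\lambda$, does not depend on the boundary rates, has
nonnegative coefficients, and has total mass $\prod_re_{k_r}(x)$. It satisfies the exchange
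relation on all $N$ bonds of the ring $\Z/N\Z$.

Consequently, $F^{\mathrm{top}}(x)$ is fixed by every product of $R$-matrices on the ring which
has no poles and returns $x$ to itself, and $F^{\mathrm{top}}(1,\dots,1)$ is stationary for the
mASEP on the ring.
\end{corollary}

After reversing the orientation of the ring, these products include the twisted cylinder
operator of \cite[Section~3.1]{ANP25}.

\begin{proof}
The degree of $\varphi_r(\sigma,\tau;x)$ is at most $k_r$. Equality holds only for
$\sigma=\tau\in\{0,1\}^N$, and then $\varphi_r=x^\sigma$. Since $\sum_rk_r=|\lambda|$, the top
degree of $F^\lambda$ is at most $|\lambda|$, and only these terms contribute to
$F^{\mathrm{top}}$.

Start a billiard with nonnegative velocities and nonnegative colors. By induction over the
collisions, points moving left have nonpositive colors, and all other points have nonnegative
colors. Hence every bounce, and every crossing with a ball moving left, is a pass of weight
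$1$. In effect, a ball leaving at the right end comes back unchanged at the left end. The
outcome is a random nonnegative configuration whose law depends only on $q$. This proves the
claims about the support, the coefficients, and the total mass.

The relations \eqref{eq:qKZ} with $0<i<N$ are homogeneous, so $F^{\mathrm{top}}$ inherits them.
Next, apply \eqref{eq:qKZ} with $i=N,N-1,\dots,0$, in this order. This expresses
$F^\lambda(x_N,x_1,\dots,x_{N-1})$ as $F^\lambda(x)$ times a product $R_N\cdots R_0$. Replace
$x$ by $Cx$ and let $C\to\infty$. Each coefficient $c_i$ in this product tends to $1$, so
\[
F^{\mathrm{top}}(x_N,x_1,\dots,x_{N-1})=F^{\mathrm{top}}(x)\,T_NT_{N-1}\cdots T_0 .
\]
For nonnegative $\mu$ we have
$\langle\mu|T_N\cdots T_0=\langle\mu_N,\mu_1,\dots,\mu_{N-1}|$. So $F^{\mathrm{top}}$ is
invariant under simultaneous rotation of $\mu$ and $x$. This gives the exchange relation on the
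bond $(N,1)$. The last two claims follow as in Corollary \ref{cor:strip} and Section
\ref{sec:ASEP}; the sum of derivatives now telescopes around the ring.
\end{proof}

\section{Connection to Koornwinder polynomials}\label{sec:Koornwinder}

In this section $p$ is generic, and we write
\[
u=-a_1-a_2,\qquad t_0=-a_1a_2,\qquad v=-a_3-a_4,\qquad t_N=-a_3a_4/p .
\]
Let $K_\lambda(x;a_1,a_2,a_3,a_4;p,q)$ be the monic Koornwinder polynomial. Our $(p,q)$ are
usually denoted by $(q,t)$. This polynomial is invariant under permutations and inversions of
the $x_i$. It equals the orbit sum of $x^\lambda$ plus terms which are lower in the dominance
order.

After reversing the order of the variables, the operators $\D_i-1+t_i$ are Noumi's operators, in
the form recalled in \cite{CGGW16}. We use the following results of Noumi \cite{Nou95} and Sahi
\cite{Sah99}. These operators define a representation of the affine Hecke algebra of type
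$\widetilde C_N$. For generic parameters, an invariant Laurent polynomial which is a joint
eigenfunction of the center of this algebra is a multiple of a Koornwinder polynomial.

\begin{corollary}\label{cor:Koornwinder}
For every partition $\lambda$,
\[
K_\lambda(x;a_1,a_2,a_3,a_4;p,q)=\sum_{\mu\in\Omega_\lambda}
\langle0|\,\QQ_0(x)\QQ_1(x)\cdots\QQ_{n-1}(x)\,|\mu\rangle .
\]
\end{corollary}

The passage from a solution of \eqref{eq:qKZ} to $K_\lambda$ is known \cite{CGGW16},
\cite{CMW24}. We include an argument in order to fix the conventions and the normalization.

\begin{proof}
Denote the right-hand side by $P$. For $i<N$ the rows of $T_i$ sum to one, so $\D_iP=P$ by
Theorem \ref{thm:qKZ}. Thus $P$ is invariant under $s_0,\dots,s_{N-1}$, which generate all
permutations and inversions.

The function $\lambda\cdot\eta$ on $\Omega_\lambda$ is maximal only at $\eta=\lambda$. By Lemma
\ref{lem:triangular}, $\langle\lambda|$ is an eigenvector of $Y_\lambda$ with a simple
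eigenvalue. By \eqref{eq:T}, this vector generates the whole space under the $T_i$. So a matrix
commuting with all $T_i$ is scalar. For each element $h$ of the Hecke algebra, \eqref{eq:qKZ}
gives $h(\D)F^\lambda=F^\lambda\,h(T)$. Taking $h$ central, we see that $P$ is a joint
eigenfunction of the center.

It remains to find the leading term. Each exponent occurring in $P$ has the form
$\kappa^0+\dots+\kappa^{n-1}$, where $\kappa^r\in\{-1,0,1\}^N$ comes from $\varphi_r$ and has at
most $k_r$ nonzero entries. The sum of its first $j$ coordinates is at most
$\sum_r\min(j,k_r)=\lambda_1+\dots+\lambda_j$. Equality for all $j$ forces
$\sigma=\tau=(1^{k_r},0^{N-k_r})$ in the $r$-th factor, for every $r$. The configuration
$\lambda^{(r)}$ is already settled for this $\sigma$, so this term sends it to $\lambda^{(r+1)}$
with weight $x^\sigma$. Hence the coefficient of $x^\lambda$ in $P$ is $1$, and $P=K_\lambda$.
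\end{proof}

At $p=1$, Corollary \ref{cor:Koornwinder} and \eqref{eq:sum} recover the factorization of
$K_\lambda$ over the columns of $\lambda$ used in \cite{CGGW16}. In the range \eqref{eq:range},
this factorization reflects the independence of the pairs $(\sigma,\tau)$ sampled in different
rounds of the algorithm.

\begin{thebibliography}{CGGW16}
\small

\bibitem[ANP25]{ANP25} A. Aggarwal, M. Nicoletti, L. Petrov, \emph{Colored interacting particle
systems on the ring: stationary measures from Yang--Baxter equations}, Compos. Math. (2025).
arXiv:2309.11865.

\bibitem[BCY24]{BCY24} G. Barraquand, I. Corwin, Z. Yang, \emph{Stationary measures for
integrable polymers on a strip}, Invent. Math. 237 (2024).

\bibitem[BT26]{BT26} A. Bufetov, Y. Tian, \emph{Stationary measures and boundary correlations for
multispecies half-line ASEP}. arXiv:2610.34530.

\bibitem[Can17]{Can17} L. Cantini, \emph{Asymmetric simple exclusion process with open boundaries
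and Koornwinder polynomials}, Ann. Henri Poincar\'e 18 (2017).

\bibitem[CGGW16]{CGGW16} L. Cantini, A. Garbali, J. de Gier, M. Wheeler, \emph{Koornwinder
polynomials and the stationary multi-species asymmetric exclusion process with open boundaries},
J. Phys. A 49 (2016). arXiv:1607.00039.

\bibitem[CKK$^+$26]{CKK26} Y. Cho, D. Kim, J. S. Kim, H. Lee, J. Liu, M. Song, \emph{An explicit
formula for Koornwinder moments and Rains' positivity conjecture}. arXiv:2606.14241.

\bibitem[CGR26]{CGR26} L. Colmenarejo, L. Gagnon, A. Ram, \emph{Formulas for Koornwinder
polynomials}. arXiv:2608.02810.

\bibitem[CMW17]{CMW17} S. Corteel, O. Mandelshtam, L. Williams, \emph{Combinatorics of the
two-species ASEP and Koornwinder moments}, Adv. Math. 321 (2017).

\bibitem[CMW22]{CMW22} S. Corteel, O. Mandelshtam, L. Williams, \emph{From multiline queues to
Macdonald polynomials via the exclusion process}, Amer. J. Math. 144 (2022).

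\bibitem[CMW24]{CMW24} S. Corteel, O. Mandelshtam, L. Williams, \emph{Rhombic staircase tableaux
and Koornwinder polynomials}. arXiv:2312.17469.

\bibitem[Def24]{Def24} C. Defant, \emph{Random combinatorial billiards and stoned exclusion
processes}. arXiv:2406.07858.

\bibitem[DEHP93]{DEHP93} B. Derrida, M. R. Evans, V. Hakim, V. Pasquier, \emph{Exact solution of a
1D asymmetric exclusion model using a matrix formulation}, J. Phys. A 26 (1993).

\bibitem[DS05]{DS05} E. Duchi, G. Schaeffer, \emph{A combinatorial approach to jumping particles},
J. Combin. Theory Ser. A 110 (2005).

\bibitem[FM07]{FM07} P. A. Ferrari, J. B. Martin, \emph{Stationary distributions of multi-type
totally asymmetric exclusion processes}, Ann. Probab. 35 (2007).

\bibitem[FV17]{FV17} C. Finn, M. Vanicat, \emph{Matrix product construction for Koornwinder
polynomials and fluctuations of the current in the open ASEP}, J. Stat. Mech. (2017).

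\bibitem[Hum90]{Hum90} J. E. Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge
University Press, 1990.

\bibitem[LP14]{LP14} A. Lazarescu, V. Pasquier, \emph{Bethe Ansatz and $Q$-operator for the open
ASEP}, J. Phys. A 47 (2014).

\bibitem[MV26]{MV26} O. Mandelshtam, J. Valencia-Porras, \emph{Type $C$ multiline queues and the
open-boundary TASEP}. arXiv:2607.24637.

\bibitem[Mar20]{Mar20} J. B. Martin, \emph{Stationary distributions of the multi-type ASEP},
Electron. J. Probab. 25 (2020).

\bibitem[Nou95]{Nou95} M. Noumi, \emph{Macdonald--Koornwinder polynomials and affine Hecke rings},
S\=urikaisekikenky\=usho K\=oky\=uroku 919 (1995).

\bibitem[OS18]{OS18} D. Orr, M. Shimozono, \emph{Specializations of nonsymmetric
Macdonald--Koornwinder polynomials}, J. Algebraic Combin. 47 (2018).

\bibitem[PEM09]{PEM09} S. Prolhac, M. R. Evans, K. Mallick, \emph{The matrix product solution of
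the multispecies partially asymmetric exclusion process}, J. Phys. A 42 (2009).

\bibitem[Ram06]{Ram06} A. Ram, \emph{Alcove walks, Hecke algebras, spherical functions, crystals
and column strict tableaux}, Pure Appl. Math. Q. 2 (2006).

\bibitem[RY11]{RY11} A. Ram, M. Yip, \emph{A combinatorial formula for Macdonald polynomials},
Adv. Math. 226 (2011).

\bibitem[Sah99]{Sah99} S. Sahi, \emph{Nonsymmetric Koornwinder polynomials and duality}, Ann. of
Math. 150 (1999).

\bibitem[Skl88]{Skl88} E. K. Sklyanin, \emph{Boundary conditions for integrable quantum systems},
J. Phys. A 21 (1988).

\bibitem[Uch08]{Uch08} M. Uchiyama, \emph{Two-species asymmetric simple exclusion process with
open boundaries}, Chaos Solitons Fractals 35 (2008).

\bibitem[Yan24]{Yan24} Z. Yang, \emph{Stationary measure for six-vertex model on a strip},
Electron. J. Probab. 29 (2024).

\end{thebibliography}
\end{document}
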